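\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\sa}{\mathsf a}
\newcommand{\sk}{\mathsf c}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Tearing Instability of Current Sheets]
{On the Tearing Instability of Plane Current Sheets:\\
Sharp Growth Rates and Nonlinear Reconnection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study symmetric current sheets in two-dimensional incompressible
magnetohydrodynamics with small resistivity $\eta$. The growth rates of the
tearing mode, derived formally by Furth, Killeen and Rosenbluth and by Coppi
et al., are proved with an error bound that is uniform in the wave number.
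The largest growth rate is $(c_*+o(1))\eta^{1/2}$, with an explicit constant
$c_*\approx0.62$. We also show that the unforced, diffusing sheet is
nonlinearly unstable and reconnects flux in a time of order
$\eta^{-1/2}\log(1/\eta)$. The proof builds on the method of Pr\"uss,
Simonett and Zacher \cite{PSZ} for two-phase flows with phase transitions.
\end{abstract}

\maketitle

{\small\noindent
{\bf Mathematics Subject Classification (2020):}\\
Primary: 76E25, 35B35, Secondary: 76W05, 35Q35, 47A56.\\[1mm]
{\bf Key words:} Resistive magnetohydrodynamics, current sheet, tearing mode,
plasmoid instability, magnetic reconnection, nonlinear instability}

\section{Introduction}

A current sheet is a thin layer across which a magnetic field reverses its
direction. In a perfect conductor the field lines on the two sides cannot
reconnect. An arbitrarily small resistivity removes this constraint, and the
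sheet is expected to break into magnetic islands long before it has diffused.
This is the {\em tearing instability}.

Let $(x,y)$ be the coordinates in the plane, and denote by
\begin{itemize}
\item $u$ the velocity and $\pi$ the total pressure,
\item $B$ the magnetic field,
\item $\eta>0$ the resistivity.
\end{itemize}
For an inviscid incompressible fluid these are related by
\begin{equation}\label{mhd}
\left\{
\begin{aligned}
\partial_tu+u\cdot\nabla u+\nabla\pi&=B\cdot\nabla B,\\
\partial_tB+u\cdot\nabla B-\eta\Delta B&=B\cdot\nabla u,\\
{\rm div}\,u={\rm div}\,B&=0.
\end{aligned}\right.
\end{equation}
By a {\em current sheet} we mean the state $u=0$, $B=(b(y),0)$, where
\[
{\bf(P)}\qquad b\text{ is odd},\quad b'\text{ is a positive Schwartz function},
\quad b'(0)=b(\infty)=1.
\]
The last condition only fixes the units. Examples are the Harris sheet
$b=\tanh y$ and the error function profile, which is produced by diffusion of
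a discontinuous field.

The linear theory goes back to Furth, Killeen and Rosenbluth \cite{FKR}. They
matched an ideal outer solution to a resistive layer at $y=0$ and predicted
that a perturbation of wave number $k$ grows at the rate
\begin{equation}\label{fkr}
\lambda\sim\Big(\frac{\Gamma(1/4)}{2\pi\Gamma(3/4)}\,\Delta'(k)\Big)^{4/5}
k^{2/5}\eta^{3/5},\qquad \eta\to0,
\end{equation}
whenever a certain index $\Delta'(k)$ is positive. Coppi et al.\ \cite{Cop},
see also Ara et al.\ \cite{Ara}, solved the layer equations for all values of
$\Delta'$. Their dispersion relation connects \eqref{fkr} with the long wave
law $\lambda\sim k^{2/3}\eta^{1/3}$ and yields a largest growth rate of order
$\eta^{1/2}$. The theories of the plasmoid instability \cite{LSC} and of
ideal tearing \cite{PV} rest on this maximum. All these results are obtained
by formal asymptotics or by numerical computation. Moreover, the sheet is not
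a steady solution of \eqref{mhd}, and Dobrott, Prager and Taylor \cite{DPT}
have questioned the usual neglect of its diffusion.

The closest exact results known to us are the energy principles of Barston
\cite{Bar} and Tasso \cite{Tas}. They give stability criteria and variational
information on growth rates for a variant of the model in which the
resistivity is nonconstant and is carried by the flow. In the mathematical
literature, Caro, Ciampa and Luc\`a \cite{CCL} construct resistive flows in
which the topology of the field lines changes, and Zhai, Zhang and Zhao
\cite{ZZZ} describe the formation of islands for the linearized ideal
equations. Neither work concerns the tearing mode. We know of no proof of
\eqref{fkr}, of the relation in \cite{Cop}, or of nonlinear instability of
the diffusing sheet on the tearing time scale.

This paper supplies such proofs for all profiles satisfying (P). The formulas
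are those of the cited authors. Our contribution is to show that they
describe the spectrum, uniformly in $k$, that no other mode competes with the
tearing mode, and that the largest rate persists in the nonlinear problem
without any forcing.

The starting point is an idea from \cite[Section 3]{PSZ}. There an interface
is moved by the flow and by phase change, and both motions respond to the
same force. Adding the two mobilities turns the eigenvalue problem into a
family of selfadjoint operators $B_\lambda$. Unstable eigenvalues are then
real, and they occur where $B_\lambda$ changes its number of negative
directions. Magnetic flux surfaces also move in two ways, with the flow and
by resistive slip. Up to a nonsymmetric term of size $\eta$, this leads to
\begin{equation}\label{Blambda}
B_\lambda=\lambda[N_\lambda+\eta]^{-1}+A,
\end{equation}
where $N_\lambda\ge0$ is the mobility of the fluid and $A$ is the second
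variation of the magnetic energy, with at most one negative direction. The
quadratic form of \eqref{Blambda} is of the type used in \cite{Bar,Tas}. We
combine it with a dual form, so that the explicit layer solution bounds the
eigenvalue from both sides. This replaces the matching procedure.

Section 2 collects what is needed on the local flow. The spectral results are
stated and proved in Section 3, see Theorem \ref{linear}. In Section 4 the
forms of Section 3 are turned into Lyapunov functionals along the diffusing
sheet. Nonlinear instability and reconnection, Theorem \ref{nonlinear},
follow in Section 5.

\section{The Local Flow}

\noindent{\bf (i) The Diffusing Sheet}\\
Let $b(t,\cdot)=e^{\eta t\partial_y^2}b$. Then $u=0$, $B=(b(t,y),0)$ is an
exact solution of \eqref{mhd}. We write $'=\partial_y$ and set
\[
q=b''/b,\qquad w(y)=(1+|y|)^{-2}.
\]
Since $b$ is odd and $b'>0$, the function $q$ is smooth and even. Both $q$
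and $\eta^{-1}\partial_tq$ are bounded in the Schwartz space for
$0\le\eta t\le1$. In particular they are $O(w^2)$, and so is $q'$.

\medskip
\noindent{\bf (ii) Local Existence}\\
Let $\Omega=(\R/\ell\mathbb Z)\times\R$ with $\ell\ge1$, and put
$h=B-(b(t,y),0)$. The perturbation $z=(u,h)$ is solenoidal and satisfies
\begin{equation}\label{pert}
\left\{
\begin{aligned}
\partial_tu+\nabla\pi&=b\partial_xh+h_2b'e_1+h\cdot\nabla h-u\cdot\nabla u,\\
\partial_th-\eta\Delta h&=b\partial_xu-u_2b'e_1+h\cdot\nabla u-u\cdot\nabla h.
\end{aligned}\right.
\end{equation}
The terms of highest order cancel in the $H^3$ energy estimate, and every
linear term couples $u$ with $h$. Therefore
\[
\frac d{dt}|z|_{H^3}^2+2\eta|\nabla h|_{H^3}^2
\le C|z|_{H^3}^3+C|u|_{H^3}|h|_{H^3},
\]
with $C$ independent of $\ell$ and $\eta$. As for the Euler equations
\cite[Chapter 3]{MB}, solenoidal data in $H^3(\Omega)$ give a unique local
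solution, which exists as long as $|z|_{H^3}$ stays bounded. By Young's
inequality and $|h|_{H^3}\le C|h|_{L_2}^{1/4}|h|_{H^4}^{3/4}$ we obtain, for
any fixed $\gamma>0$ and small $\eta$,
\begin{equation}\label{H3}
\frac d{dt}|z|_{H^3}^2\le\gamma\eta^{1/2}|z|_{H^3}^2+C_\gamma\eta^{-5}|z|_{L_2}^2
\qquad\text{as long as }|z|_{H^3}\le\eta .
\end{equation}

\medskip
\noindent{\bf (iii) The Reconnected Flux}\\
A solution is called {\em symmetric} if $u_1,B_2$ are even in $y$ and
$u_2,B_1$ are odd. This property is preserved in time, by uniqueness. For
symmetric solutions the fluid does not cross the line $y=0$, and
\[
\cR(t)=\int_0^\ell|B_2(t,x,0)|\,dx
\]
is the magnetic flux which connects the two sides of the sheet. If $\eta=0$,
then $\partial_tB_2+\partial_x(u_1B_2)=0$ on $y=0$, and $\cR$ is constant.
Thus any growth of $\cR$ is due to reconnection.

\section{Linear Stability of Current Sheets}

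\noindent{\bf 1.}\, Let $k>0$ and $\nabla^\perp=(\partial_y,-\partial_x)$.
For $h=\nabla^\perp(\psi(y)\cos kx)$ and $u=\nabla^\perp(\phi(y)\sin kx)$,
the linear part of \eqref{pert} becomes
\begin{equation}\label{lin}
\partial_t\psi=kb\phi-\eta D\psi,\qquad \partial_tD\phi=-kbA\psi,
\end{equation}
where $D=-\partial_y^2+k^2$ and $A=D+q$. In this section $b$ is frozen at
$t=0$, as in \cite{FKR}. In $X=H^1(\R)\times H^1(\R)$ we define, for
$0\le s\le1$,
\[
L^s(\psi,\phi)=\big(kb\phi-\eta A\psi+s\eta q\psi,\;-kD^{-1}bA\psi\big),
\]
with domain $H^3(\R)\times H^1(\R)$. The generator of \eqref{lin} is
$L=L^1$. For $s=0$, elimination of $\phi$ from the eigenvalue problem gives
$B_\lambda\psi=0$, with $B_\lambda$ as in \eqref{Blambda} and
$N_\lambda=\lambda^{-1}k^2bD^{-1}b$.

The space $X$ is the sum of the invariant subspaces $X_+$ ($\psi$ even,
$\phi$ odd) and $X_-$ ($\psi$ odd, $\phi$ even). Symmetric perturbations
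belong to $X_+$. All functions below have a parity, so we let $\|\cdot\|$
and $(\cdot|\cdot)$ refer to $L_2(0,\infty)$. We write
\[
\|\psi\|_D^2=\|\psi'\|^2+k^2\|\psi\|^2,\quad \|f\|_{D^{-1}}^2=(D^{-1}f|f),
\quad \alpha(\psi)=\|\psi\|_D^2+(q\psi|\psi),
\]
and $\|(\psi,\phi)\|_X^2=\|\psi\|_D^2+\|\phi\|_D^2$.

If the terms containing $q$ are deleted from $L^s$, what remains is a bounded
skew-adjoint perturbation of ${\rm diag}(-\eta D,0)$. The deleted terms are
bounded and relatively compact. Hence the spectrum of $L^s$ in
$\re\lambda>0$ consists of isolated eigenvalues of finite algebraic
multiplicity.

\medskip
\noindent{\bf 2. The outer solution.}\,
For $k\ge0$ let $f_k$ be the solution of $Af=0$ with $e^{ky}f_k(y)\to1$ as
$y\to+\infty$. Note that $f_0=b$. The index of \cite{FKR} is
\[
\Delta'(k)=2f_k'(0)/f_k(0),\qquad k>0.
\]

\begin{proposition}\label{outer}
{\bf (i)} For $k>0$ we have $f_k>0$ on $[0,\infty)$, and for $y_0\ge0$ and
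$\psi\in H^1$,
\begin{equation}\label{jacobi}
\int_{y_0}^\infty\!\big(|\psi'|^2+(k^2+q)|\psi|^2\big)
=\int_{y_0}^\infty\! f_k^2\,|(\psi/f_k)'|^2-\frac{f_k'(y_0)}{f_k(y_0)}|\psi(y_0)|^2 .
\end{equation}
The function $\Delta'$ is strictly decreasing, $k\Delta'(k)\to2$ as $k\to0$,
and $\Delta'$ has exactly one zero $k_c$. Moreover
$\alpha(\psi)\ge(k^2-k_c^2)\|\psi\|^2$, and
\begin{equation}\label{dirichlet}
\alpha(\psi)=\|b(\psi/b)'\|^2+k^2\|\psi\|^2\qquad\text{if }\psi(0)=0.
\end{equation}
{\bf (ii)} Fix $k_1<k_c$ and let $0<k\le k_1$. Set
\[
m=2/\Delta',\quad g=f_k/f_k'(0),\quad \rho=g/(y+m),\quad \tilde\rho=\rho y/b,
\]
and let $g_1$ solve $Ag_1=0$, $g_1(0)=1$, $g_1'(0)=0$. Uniformly in $k$ and
$y\ge0$,
\begin{gather*}
m\asymp k,\qquad g\asymp e^{-ky}\min(y+m,1),\qquad |g'|\le C,\qquad
\|\tilde\rho\|_D\le C,\\
|\rho-1|+|\tilde\rho-1|\le C\min(y^2,1),\qquad |g_1|\le C(1+y)e^{ky}.
\end{gather*}
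\end{proposition}

\begin{proof}
The function $v_k=e^{ky}f_k$ solves the Volterra equation
\[
v_k(y)=1+\int_y^\infty\frac{1-e^{-2k(z-y)}}{2k}\,q(z)v_k(z)\,dz .
\]
So $v_k$ and $v_k'$ depend continuously on $k\ge0$, uniformly in $y\ge0$,
and $v_k-1$ and $v_k'$ decay rapidly, uniformly in $k$. Since $b''=qb$,
\[
f_kb'-f_k'b=k^2\int_y^\infty f_kb .
\]
If $f_k$ had a largest zero $y\ge0$, the left side would be nonpositive
there and the right side positive. Hence $f_k>0$. At $y=0$ the formula gives
$f_k(0)/k\to1$, while $f_k'(0)\to1$.

Identity \eqref{jacobi} follows by expanding the square and integrating by
parts. So does \eqref{dirichlet}, with Hardy's inequality. By \eqref{jacobi},
$-\Delta'/2=\min\{\alpha(\psi):\psi(0)=1\}$, which increases strictly to
$+\infty$ with $k$. Also $\alpha\ge0$ for $k=k_c$. This proves (i).

For (ii), note that $f_k'(0)$ is continuous and positive on $[0,k_1]$, and
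that $g(0)=m$, $g'(0)=1$. On $[0,1]$ the differential equation yields
\[
g=(y+m)(1+O(y^2)),\qquad g'=1+O(y(y+m)),
\]
and hence $\rho'=O(y)$. Away from $y=0$ the bounds for $g$ follow from the
continuity and positivity of $v_k$. For $y\ge1$ we get
$|\tilde\rho|\le Ce^{-ky}$ and $|\tilde\rho'|\le C(ke^{-ky}+y^{-2})$, which
bounds $\|\tilde\rho\|_D$. Finally, apply Gronwall's inequality to
$g_1=\cosh ky+\int_0^yk^{-1}\sinh(k(y-z))\,q(z)g_1(z)\,dz$.
\end{proof}

\noindent{\bf 3. The resistive layer.}\, For $0<\Lambda<1$ put
\[
\mu(\Lambda)=\frac{4(1-\Lambda)}{\pi\Lambda}\,
\frac{\Gamma((\Lambda+5)/4)}{\Gamma((\Lambda+3)/4)} .
\]
Then $1+\mu\asymp1/\Lambda$. The logarithmic derivative of $\Lambda^{1/6}\mu$
is at most $-\frac5{6\Lambda}-\frac1{1-\Lambda}+\frac1{\Lambda+3}<0$, so this
function decreases from $\infty$ to $0$. For $0<k<k_c$ we may therefore
define $\Lambda$, $\lambda_*$ and $\delta$ by
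\begin{equation}\label{coppi}
\Lambda^{1/6}\mu(\Lambda)=\frac2{\Delta'(k)}\Big(\frac k\eta\Big)^{1/3},\quad
\lambda_*=\Lambda^{2/3}k^{2/3}\eta^{1/3},\quad
\delta=\Lambda^{1/6}\Big(\frac\eta k\Big)^{1/3}.
\end{equation}
This is the dispersion relation of \cite{Cop}: $\lambda_*$ is the predicted
growth rate and $\delta$ is the width of the layer. With $d=m+\delta$ we have
\begin{equation}\label{scales}
m=\delta\mu,\quad \frac{\lambda_*}\eta=\frac\Lambda{\delta^2},\quad
\frac{\lambda_*^2}{k^2}=\Lambda\delta^2,\quad d\asymp\frac\delta\Lambda,\quad
\frac\eta{\lambda_*}\asymp\delta d .
\end{equation}
For fixed $k$ and $\eta\to0$ we get $\Lambda\to0$ and
$\delta\asymp\eta^{2/5}$, and $\lambda_*$ is asymptotic to the right side of
\eqref{fkr}. If $k\eta^{-1/4}\to0$, then $\Lambda\to1$ and
$\lambda_*\sim k^{2/3}\eta^{1/3}$.

The function $\Lambda^{3/2}\mu$ tends to zero at both ends of $(0,1)$. Let
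$\Lambda_*$ be a point where it is maximal, and set
\[
c_*=\big(\Lambda_*^{3/2}\mu(\Lambda_*)\big)^{1/2},\qquad
\kappa_*=\big(\Lambda_*^{1/6}\mu(\Lambda_*)\big)^{3/4}.
\]
Numerically $c_*\approx0.62$ and $\kappa_*\approx1.4$; these values are not
used. By \eqref{coppi}, $\lambda_*^2=\eta\,(k/m)\Lambda^{3/2}\mu$. Here
$k/m\to1$ as $k\to0$, and $\Lambda\to0$ as $\eta\to0$ uniformly for $k$ in
compact subsets of $(0,k_c)$. Consequently, as $\eta\to0$,
\begin{equation}\label{max}
\sup_{0<k\le k_1}\lambda_*\sim c_*\eta^{1/2},\qquad
\lambda_*\sim c_*\eta^{1/2}\ \text{ for }k=\kappa_*\eta^{1/4}.
\end{equation}

The next result describes the classical layer solution of \cite{Cop,Ara}. We
derive it by Fourier transform, as in \cite{PS}, because we need bounds that
are uniform in $\Lambda$.

\begin{proposition}\label{layer}
For $0<\Lambda<1$ there are smooth real functions $J,\Psi$ (even) and $\Xi$
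(odd) of a variable $Y$ such that
\[
\Psi=Y\Xi+J/\Lambda,\qquad \Lambda\Xi''=-YJ,\qquad \Psi''=J,
\]
and, for $Y\ge0$,
\begin{equation}\label{Psi}
\Psi(Y)=\int_0^\infty\!\big(\mu+\max(Y,Z)\big)J(Z)\,dZ,\qquad\int_0^\infty\! J=1.
\end{equation}
Uniformly in $\Lambda$ we have $|J|\le C(1+Y)^{-4}$,
$\Lambda|\Xi'|\le C(1+Y)^{-2}$, and
\[
I:=\int_0^\infty\! J\Psi=I_1+I_2\asymp\frac1\Lambda,\qquad\text{where }
I_1=\frac1\Lambda\int_0^\infty\! J^2,\quad I_2=\Lambda\int_0^\infty\!\Xi'^2 .
\]
\end{proposition}

\begin{proof}
Let $a=(\Lambda-1)/4$, let $U$ be Kummer's function of the second kind, and
set
\[
F(\omega)=e^{-\omega^2/2}\,U(a,-\tfrac12,\omega^2)/U(a,-\tfrac12,0),\qquad\omega\ge0.
\]
Kummer's equation gives $F''-2F'/\omega-\omega^2F=\Lambda F$. By the
connection formula \cite[(13.2.42)]{NIST}, $F$ is smooth on $[0,\infty)$ and
\[
F=1-\frac\Lambda2\omega^2+\frac83\frac{\Gamma(a+3/2)}{\Gamma(a)}\omega^3+O(\omega^4)
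=1-\frac\Lambda2\omega^2-\frac{\pi\Lambda\mu}6\omega^3+O(\omega^4).
\]
All derivatives of $F$ decay rapidly, uniformly for $\Lambda\in[0,1]$. Put
\[
J(Y)=\frac2\pi\int_0^\infty F(\omega)\cos\omega Y\,d\omega .
\]
Integration by parts shows $J=-2\Lambda\mu Y^{-4}+O(Y^{-6})$, uniformly in
$\Lambda$. Further, $\int_0^\infty J=F(0)=1$,
$\int_0^\infty Y^2J=-F''(0)=\Lambda$, and
$\int_0^\infty J^2=\frac2\pi\int_0^\infty F^2\asymp1$.

Define $\Xi(0)=0$, $\Lambda\Xi'=\int_Y^\infty ZJ\,dZ$ and
$\Psi=Y\Xi+J/\Lambda$. The cosine transform of
$\Lambda\Psi''=-Y^2J+2\Lambda\Xi'+J''$ equals
$F''-2F'/\omega-\omega^2F=\Lambda F$. Hence $\Psi''=J$. Since
$\Xi(\infty)=\Lambda^{-1}\int_0^\infty Y^2J=1$ and
$\Xi'=-\mu Y^{-2}+O(Y^{-4})$, we find $\Psi=Y+\mu+o(1)$ at infinity. This
gives \eqref{Psi}. Finally,
$\int_0^\infty YJ\Xi=-\Lambda\int_0^\infty\Xi''\Xi=I_2$.
\end{proof}

\noindent{\bf 4. The eigenvalue problem.}\,
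The following theorem is our main result on the linearized equations.

\begin{theorem}\label{linear}
Let $b$ satisfy {\rm(P)}.
\begin{itemize}
\item[{\bf (i)}] Let $k_1<k_c$ and $0<\eps\le1/4$. There are $\delta_0,C>0$
such that, if $0<k\le k_1$ and $\delta\le\delta_0$, then $L$ has in $X_+$
exactly one eigenvalue with $\re\lambda\ge\eps\lambda_*$. It is real and
algebraically simple, and
\[
|\lambda/\lambda_*-1|\le C\delta^{1/2}.
\]
The condition on $\delta$ holds whenever $k\ge\delta_0^{-3}\eta$. In
particular, \eqref{fkr} is valid for each $k\in(0,k_c)$.
\item[{\bf (ii)}] For small $\eta$ and all $k>0$, the spectrum of $L$ in
$X_-$ lies in $\re\lambda\le C\eta^{2/3}$.
\item[{\bf (iii)}] If $\Delta'(k)<0$, then the spectrum of $L$ lies in
$\re\lambda\le C\eta/(k^2-k_c^2)$.
\item[{\bf (iv)}] As $\eta\to0$,
\[
\sup\{\re\lambda:\ \lambda\text{ in the spectrum of }L,\ k>0\}
=(c_*+o(1))\,\eta^{1/2},
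\]
and this rate is attained asymptotically at $k=\kappa_*\eta^{1/4}$.
\end{itemize}
\end{theorem}

The proof uses two families of quadratic forms. For $\sigma>0$, even
$\psi\in H^1$, odd $\xi\in H^1$ and even $j\in L_2$ let
\begin{align*}
T_\sigma(\psi,\xi)&=\frac\sigma\eta\|\psi-b\xi\|^2+\frac{\sigma^2}{k^2}\|\xi\|_D^2,
& W_\sigma(\psi,\xi)&=\alpha(\psi)+T_\sigma(\psi,\xi),\\
M_\sigma(j)&=\frac\eta\sigma\|j\|^2+\frac{k^2}{\sigma^2}\|bj\|_{D^{-1}}^2,
& Q_\sigma(\psi)&=\alpha(\psi)+M_\sigma(A\psi),
\end{align*}
where $\psi\in H^2$ in the last definition. The minimum of $W_\sigma$ over
$\xi$ is the form of $B_\sigma$, and $Q_\sigma$ is its dual. Observe that
\begin{equation}\label{mono}
T_{\theta\sigma}\ge\theta T_\sigma,\qquad
M_{\theta\sigma}\le\theta^{-1}M_\sigma\qquad\text{for }\theta\ge1 .
\end{equation}

\begin{proposition}\label{twosided}
Fix $k_1<k_c$. There is $C_0$ such that for $0<k\le k_1$, small $\delta$ and
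$\lambda_\pm=(1\pm C_0\delta^{1/2})\lambda_*$ the following holds.\\
{\bf (i)} $W_{\lambda_-}$ takes a negative value, $Q_{\lambda_-}\ge0$, and
$W_{\lambda_+}\ge0$.\\
{\bf (ii)} For $\eps>0$ and $\sigma\ge(1+\eps)\lambda_+$ we have
$W_\sigma\ge c_\eps\big(T_\sigma+d\|w\psi\|^2\big)$, with $c_\eps>0$.
\end{proposition}

\begin{proof}
(a) We first show that {\em $W_\sigma$ and $Q_\sigma$ cannot both take
negative values}. Suppose $W_\sigma(\psi,\xi)<0$ and
$Q_\sigma(\tilde\psi)<0$, and let $j=A\tilde\psi$. By \eqref{dirichlet},
$\alpha$ is not negative definite on any two-dimensional space. Since
$\alpha(\psi)$ and $\alpha(\tilde\psi)$ are negative, this implies the
reverse Cauchy--Schwarz inequality
$\alpha(\psi)\alpha(\tilde\psi)\le|(j|\psi)|^2$. On the other hand,
$(j|\psi)=(j|\psi-b\xi)+(bj|\xi)$, and so
\[
|(j|\psi)|^2\le M_\sigma(j)\,T_\sigma(\psi,\xi)<\alpha(\tilde\psi)\alpha(\psi),
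\]
a contradiction.

\medskip\noindent
(b) Next we construct a test pair for $W$. Let $Y=y/\delta$ and
$V=\Psi/(Y+\mu)$, and set, for $y\ge0$,
\[
\psi=g(y)V(Y)=\delta\rho(y)\Psi(Y),\qquad \xi=\tilde\rho(y)\,\Xi(Y).
\]
By \eqref{Psi}, the function $(Y+\mu)^2V'=(Y+\mu)\Psi'-\Psi$ is bounded by
$C(1+\mu)(1+Y)^{-2}$. Its derivative is $(Y+\mu)J$, and its value at $0$ is
$-\mu V(0)$. Integration by parts gives
\[
\int_0^\infty(Y+\mu)^2V'^2\,dY-\mu V(0)^2=-I .
\]
Therefore \eqref{jacobi} yields
\[
\alpha(\psi)=-\delta I+\delta\int_0^\infty(\rho^2-1)(Y+\mu)^2V'^2\,dY
=-\delta I+O(\delta^3).
\]
Here we used $|\rho^2-1|\le C\delta^2Y^2$ and $Y(1+\mu)/(Y+\mu)\le1+Y$. As
$\psi-b\xi=\delta\rho J/\Lambda$, we obtain from \eqref{scales}
\[
\frac{\lambda_*}\eta\|\psi-b\xi\|^2=\delta I_1+O(\delta^3/\Lambda).
\]
Further, $|\Xi|\le C/\Lambda$ and $\|\tilde\rho\|_D\le C$ imply
\[
\|\xi\|_D\le\delta^{-1/2}\big(I_2/\Lambda+C\delta^2/\Lambda^2\big)^{1/2}+C/\Lambda,
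\]
so that $(\lambda_*/k)^2\|\xi\|_D^2\le\delta I_2+C\delta^{3/2}/\Lambda$.
Altogether $T_{\lambda_*}(\psi,\xi)\le\delta I(1+C\delta^{1/2})$. By
\eqref{mono}, $W_{\lambda_-}(\psi,\xi)<0$ if $C_0$ is large.

\medskip\noindent
(c) As a test function for $Q$ we take $\tilde\psi=A^{-1}j$ with
$j=\delta^{-1}(y/b)J(y/\delta)$. On even functions, viewed on $(0,\infty)$,
$A^{-1}$ has the kernel $-g_1(y_<)g(y_>)$, where $y_<=\min(y,z)$ and
$y_>=\max(y,z)$. Proposition \ref{outer}, applied separately for $y_>\le1$
and $y_>\ge1$, gives
\[
\Big|g_1(y_<)g(y_>)\frac{y\,z}{b(y)b(z)}-(m+y_>)\Big|\le Cy_>^2(1+y_<)^2 .
\]
With \eqref{Psi} and the decay of $J$ it follows that
$\alpha(\tilde\psi)=-\delta I+O(\delta^2)$. Moreover,
$(\eta/\lambda_*)\|j\|^2=\delta I_1+O(\delta^3/\Lambda)$. Since
$bj=-\Lambda\Xi''(y/\delta)$, every odd $\xi$ satisfies
$(bj|\xi)=\Lambda\delta\,(\Xi'(\cdot/\delta)|\xi')$. Hence
$(k/\lambda_*)^2\|bj\|_{D^{-1}}^2\le\delta I_2$. Thus
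$M_{\lambda_*}(j)\le\delta I(1+C\delta^2)$, and
$Q_{\lambda_+}(\tilde\psi)<0$ if $C_0$ is large. Steps (a)--(c) prove (i).

\medskip\noindent
(d) Let $\sigma\ge(1+\eps)\lambda_+$. By (i) and \eqref{mono},
$W_\sigma\ge\frac\eps{1+\eps}T_\sigma$. Write $T=T_{\lambda_*}(\psi,\xi)$.
From $|b|\le Cy$, $|\xi(y)|^2\le y\|\xi'\|^2$ and \eqref{scales} we get
\[
\int_0^\delta|\psi|^2\le2\|\psi-b\xi\|^2+C\delta^4\|\xi'\|^2\le C\delta d\,T .
\]
So there is $y_0\in(\delta/2,\delta)$ with $|\psi(y_0)|^2\le CdT$. Since
$g(y_0)\asymp d\le C$ and $|g'|\le C$, identity \eqref{jacobi} shows
\[
P:=\int_{y_0}^\infty g^2|(\psi/g)'|^2\le\alpha(\psi)+CT .
\]
For $y\ge y_0$, the bounds on $g$ now give
\begin{equation}\label{point}
|\psi(y)|^2\le2g(y)^2\Big(\frac{|\psi(y_0)|^2}{g(y_0)^2}+P\int_{y_0}^yg^{-2}\Big)
\le\frac{C(1+y)}d\,(T+P).
\end{equation}
Therefore $d\|w\psi\|^2\le C(T+P)\le C(W_\sigma+T_\sigma)$, and (ii) follows.
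\end{proof}

We also need an estimate that covers all wave numbers at once.

\begin{proposition}\label{uniform}
Let $\eps>0$ and $\sigma=(1+\eps)c_*\eta^{1/2}$. There is $c>0$ such that for
small $\eta$ and all $k>0$,
\[
W_\sigma(\psi,\xi)\ge c\big(T_\sigma(\psi,\xi)+\eta^{1/4}\|w\psi\|^2\big).
\]
\end{proposition}

\begin{proof}
Take $k_1=k_c/2$. If $\eta^{3/4}\le k\le k_1$, then $\delta\le\eta^{1/12}$.
Also $d\ge ck$ and $d\ge c(\eta/k)^{1/3}$, so that $d\ge c\eta^{1/4}$. The
claim follows from \eqref{max} and Proposition \ref{twosided}(ii).

If $k_1\le k\le2k_c$, then $W_\sigma-\frac12T_\sigma$ dominates the form
$W_{\sigma/8}$ belonging to the wave number $k_1$. Proposition
\ref{twosided}(ii) applies to the latter, since $\lambda_*=O(\eta^{3/5})$ at
$k_1$. If $k\ge2k_c$, use $\alpha(\psi)\ge3k_c^2\|\psi\|^2$.

Finally, if $k\le\eta^{3/4}$, then
\[
\|w\psi\|^2\le C\big(\|\psi-b\xi\|^2+\|\xi'\|^2\big)\le C\eta^{1/2}T_\sigma,
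\]
while $\alpha(\psi)\ge-C\|w\psi\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $(\psi,\phi)$ be an eigenfunction of $L^s$ in $X_+$ or $X_-$, with
eigenvalue $\lambda$ and $\sigma=\re\lambda>0$. Clearly $\psi\ne0$. Put
\[
\xi=k\phi/\lambda,\quad\chi=\psi-b\xi,\quad j=A\psi,\quad
\sa=\|\chi\|^2/\eta,\quad \sk=\|\xi\|_D^2/k^2 .
\]
The equations read
\begin{equation}\label{ev}
\lambda\chi=-\eta j+s\eta q\psi,\qquad\lambda^2D\xi=-k^2bj .
\end{equation}
Inserting them into $\alpha(\psi)=(j|\chi)+(bj|\xi)$ we obtain
\begin{equation}\label{evid}
\alpha(\psi)+\lambda\sa+\lambda^2\sk=r:=s(q\psi|\chi).
\end{equation}
Multiply by $\bar\lambda$ and take real parts. For $0<\theta<1$, Young's
inequality gives
\[
\sigma\big(\alpha(\psi)+|\lambda|^2\sk\big)+(1-\theta)|\lambda|^2\sa
\le\frac\eta{4\theta}\|q\psi\|^2 ,
\]
and hence, with the same formula for $W$ in both parities,
\begin{equation}\label{evW}
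W_{(1-\theta)|\lambda|}(\psi,\xi)\le\frac{C\eta}{\theta\sigma}\|w\psi\|^2 .
\end{equation}

\medskip\noindent
{\bf (i)} (a) We begin with $s=0$, following \cite{PSZ}. The imaginary part
of \eqref{evid} is $\im\lambda\,(\sa+2\sigma\sk)=0$, so $\lambda$ is real.
For $\lambda>0$, \eqref{ev} is the Euler--Lagrange system of $W_\lambda$. By
\eqref{dirichlet}, $W_\lambda$ is coercive on the subspace $\psi(0)=0$. Hence
\[
\Theta(\lambda)=\min\{W_\lambda(\psi,\xi):\psi(0)=1\}
\]
is attained at a unique pair, and $\lambda$ is an eigenvalue if and only if
$\Theta(\lambda)=0$. The eigenspace is then spanned by the minimizer. The
function $\Theta$ is continuous and strictly increasing, and
$\Theta(\lambda_-)<0\le\Theta(\lambda_+)$ by Proposition \ref{twosided}.
Thus $L^0$ has exactly one eigenvalue $\lambda_0$ in the right half-plane,
and $\lambda_-<\lambda_0\le\lambda_+$.

The operator $L^0$ is symmetric with respect to the form
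$(A\psi|\tilde\psi)-(D\phi|\tilde\phi)$. On the eigenfunction this form has
the value $\alpha(\psi)-\|\phi\|_D^2$, which is negative by \eqref{evid}. So
the eigenfunction is not in the range of $\lambda_0-L^0$, and $\lambda_0$ is
algebraically simple.

\medskip\noindent
(b) Now let $0\le s\le1$ and $\sigma\ge\eps\lambda_*$. If
$|\lambda|\ge4\lambda_*$, then Proposition \ref{twosided}(ii), \eqref{evW}
with $\theta=1/2$, and \eqref{scales} give
\[
c\,d\|w\psi\|^2\le W_{2\lambda_*}(\psi,\xi)\le C\delta d\|w\psi\|^2 .
\]
This is impossible for small $\delta$. Hence
$|\lambda|\asymp\sigma\asymp\lambda_*$. Let $T=|\lambda|\sa+|\lambda|^2\sk>0$.
By Proposition \ref{twosided}(ii) and \eqref{evid},
$d\|w\psi\|^2\le CW_{2\lambda_*}\le C(T+|r|)$. Therefore
\[
|r|^2\le C\frac\eta{|\lambda|}\|w\psi\|^2\,T\le C\delta\,T(T+|r|).
\]
We conclude that
\[
|r|\le C\delta^{1/2}T,\qquad \frac\eta{|\lambda|}\|q\psi\|^2\le C\delta T .
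\]
The imaginary part of \eqref{evid} now shows
$|\im\lambda|\le C\delta^{1/2}\lambda_*$. Using \eqref{evid} once more, and
then \eqref{ev}, we find
\[
\alpha(\psi)=-T\big(1+O(\delta^{1/2})\big),\qquad
M_{|\lambda|}(j)\le T(1+C\delta^{1/2}).
\]
If $|\lambda|\ge\lambda_+$, then
$0\le W_{\lambda_+}(\psi,\xi)\le\alpha(\psi)+(\lambda_+/|\lambda|)T$. If
$|\lambda|\le\lambda_-$, then
$0\le Q_{\lambda_-}(\psi)\le\alpha(\psi)+(|\lambda|/\lambda_-)M_{|\lambda|}(j)$.
In all cases it follows that $|\lambda-\lambda_*|\le C\delta^{1/2}\lambda_*$.

\medskip\noindent
(c) By (b), the circle $|\lambda-\lambda_*|=\lambda_*/2$ lies in the
resolvent set of $L^s$ in $X_+$ for all $s\in[0,1]$. The associated Riesz
projection is continuous in $s$, and by (a) it has rank one. So $L$ has a
single simple eigenvalue inside the circle. It is real because $L$ is a real
operator, and by (b) there is no other one with
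$\re\lambda\ge\eps\lambda_*$.

\medskip\noindent
{\bf (ii)} Let $\psi$ be odd, $s=1$ and $\sigma\ge\eta^{2/3}$. Testing the
two eigenvalue equations with $j$ and $\phi$ gives
\[
\sigma\big(\alpha(\psi)+\|\phi\|_D^2\big)+\eta\|j\|^2=\eta\,\re(q\psi|j).
\]
Since $\alpha(\psi)\ge0$, this implies $\|j\|\le\|q\psi\|$. Polarizing
\eqref{dirichlet} we see that
$|(q\psi|j)|\le C\alpha(\psi)+\alpha(\psi)^{1/2}\|q'\psi\|$. Hence, for small
$\eta$,
\begin{equation}\label{odd}
\alpha(\psi)+\|\phi\|_D^2\le C(\eta/\sigma)^2\|w\psi\|^2 .
\end{equation}
We bound $\|w\psi\|$ in two ways. First,
$\min(k,1)\|w\psi\|^2\le C\alpha(\psi)$. For $k\le k_c/2$ this follows as in
\eqref{point}, with $y_0=0$, $P=\alpha(\psi)$ and $m$ in place of $d$. For
larger $k$ it follows from \eqref{dirichlet}. Second,
$\|w\psi\|\le\|\chi\|+C\sup|\xi|$, where
\[
\|\chi\|\le2\eta\|q\psi\|/\sigma,\qquad
\sup|\xi|^2\le\|\xi\|_D^2/k\le k\|\phi\|_D^2/\sigma^2 .
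\]
Thus $\|w\psi\|^2\le Ck\|\phi\|_D^2/\sigma^2$. Inserting the two bounds into
\eqref{odd} yields $\sigma^2\min(k,1)\le C\eta^2$ and $\sigma^4\le C\eta^2k$.
Together they give $\sigma\le C\eta^{2/3}$.

\medskip\noindent
{\bf (iii)} Combine \eqref{evW} with $\alpha(\psi)\ge(k^2-k_c^2)\|\psi\|^2$.

\medskip\noindent
{\bf (iv)} Suppose $L$ has an eigenvalue in $X_+$ with
$(1-\eps)\sigma\ge(1+\eps)c_*\eta^{1/2}$. Then Proposition \ref{uniform} and
\eqref{evW} imply $c\eta^{1/4}\le C\eta^{1/2}$, which fails for small $\eta$.
With (ii) this proves the upper bound. The lower bound follows from (i) and
\eqref{max}.
\end{proof}

\section{Growth along the Diffusing Sheet}

\noindent{\bf 1.}\, We now let $b$ and $q$ in \eqref{lin} depend on time as
in Section 2, for $0\le t\le\eta^{-3/5}$. Fix $\eps\in(0,1/2)$ and put
\[
\sigma_\pm=(1\pm\eps)c_*\eta^{1/2},\qquad k_0=\kappa_*\eta^{1/4}.
\]
The forms $\alpha$, $T_\sigma$, $W_\sigma$ are from now on built from $b(t)$
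and $q(t)$.

Proposition \ref{uniform} remains valid for them. Indeed, $\alpha(\psi)$
differs from its value at $t=0$ by at most $C\eta t\|w\psi\|^2$. Moreover,
$b(t)\xi=b(0)\tilde\xi$ with $\tilde\xi=\xi\,b(t)/b(0)$, and $b(t)/b(0)-1$ is
a Schwartz function of size $\eta t$. As $\xi$ is odd, it follows that
$\|\tilde\xi\|_D=(1+O(\eta t))\|\xi\|_D$. Since $\eta t\le\eta^{2/5}$ is much
smaller than $\eta^{1/4}$, these errors are absorbed.

\medskip
\noindent{\bf 2.}\, Let $(\psi,\phi)$ be a smooth solution of \eqref{lin} in
$X_+$, and let $\xi$ be an odd solution of $\partial_t\xi=k\phi$. For
$\sigma>0$ define
\[
\zeta=\phi-\frac\sigma k\xi,\qquad\cG_\sigma=W_\sigma(\psi,\xi)+\|\zeta\|_D^2 .
\]
Growth bounds obtained from a $\sigma$-dependent energy are familiar from the
Rayleigh--Taylor problem, see Guo and Tice \cite{GT}. With $\chi=\psi-b\xi$,
$j=A\psi$ and $R=j+\sigma\chi/\eta$, the equations and
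$\partial_tb=\eta qb$ give
\begin{align*}
(\partial_t-\sigma)\psi&=kb\zeta-\eta R+\eta q\psi,&
(\partial_t-\sigma)\chi&=-\eta R+\eta q\chi,\\
(\partial_t+\sigma)D\zeta&=-kbj-(\sigma^2/k)D\xi,&
(\partial_t-\sigma)\xi&=k\zeta .
\end{align*}
The terms that couple $\zeta$ with $j$ and $\xi$ cancel, and we arrive at
\begin{equation}\label{Gid}
\begin{split}
\dot\cG_\sigma-2\sigma\cG_\sigma
=&-4\sigma\|\zeta\|_D^2-2\eta\|R\|^2+2\eta\,\re(R|q\psi)\\
&-2\sigma\,\re(\chi|q(\psi-\chi))+(\partial_tq\,\psi|\psi).
\end{split}
\end{equation}
Write $\cG_\pm=\cG_{\sigma_\pm}$. By Proposition \ref{uniform},
\begin{equation}\label{Gcoer}
\|w\psi\|^2+\|(\psi,\phi)\|_X^2\le C\eta^{-1/4}\cG_+,\qquad
\|\chi\|^2\le C\eta^{1/2}\cG_+ .
\end{equation}
The right side of \eqref{Gid} is at most
$C\eta\|w\psi\|^2+C\sigma\|\chi\|(\|w\psi\|+\|\chi\|)$. Hence
\begin{equation}\label{Gineq}
\dot\cG_\pm\le2\sigma_\pm\cG_\pm+C\eta^{5/8}\cG_+ .
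\end{equation}

\medskip
\noindent{\bf 3.}\, Take the period $\ell=2\pi/k_0$. Let $S(t,\tau)$ be the
evolution operator of the linear part of \eqref{pert}, acting on symmetric
solenoidal fields in $L_2(\Omega)$.

\begin{proposition}\label{evolution}
Let $K>0$ and $4\eps c_*K\le1/16$. There are absolute constants $C_n$ such
that the following holds for each $n\ge3$ and all sufficiently small $\eta$.\\
{\bf (i)} $|S(t,\tau)|\le\eta^{-1}e^{\sigma_+(t-\tau)}$ for
$0\le\tau\le t\le\eta^{-3/5}$.\\
{\bf (ii)} There is a real solution $z_1(t)=S(t,0)z_1(0)$ of wave number
$k_0$, with $|z_1(0)|_{H^n}\le\eta^{-C_n}$, such that
\[
|z_1(t)|_{L_2}\le\eta^{-1}e^{\sigma_+t},\qquad
|\psi(t,0)|\ge\eta^{1/4}e^{\sigma_+t},\qquad
0\le t\le K\eta^{-1/2}\log(1/\eta).
\]
\end{proposition}

\begin{proof}
Since $\eta^{5/8}\eta^{-3/5}\to0$, inequality \eqref{Gineq} implies
\begin{equation}\label{Gup}
\cG_+(t)\le2e^{2\sigma_+(t-\tau)}\cG_+(\tau).
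\end{equation}
For $k\ge k_0$, the choice $\xi(\tau)=0$ gives
$\cG_+(\tau)\le C\eta^{-1}\|(\psi,\phi)(\tau)\|_X^2$. By \eqref{Gcoer} and
density, the propagator of this mode has norm at most
$C\eta^{-5/8}e^{\sigma_+(t-\tau)}$. For the mode $k=0$ we have $u_2=h_2=0$,
$u_1$ is constant in time, and $h_1$ solves the heat equation. Plancherel's
theorem now gives (i).

For (ii), take as initial value the real eigenfunction of $L^0$ with $k=k_0$
and eigenvalue $\lambda_0\sim c_*\eta^{1/2}$, and let
$\xi(0)=k\phi(0)/\lambda_0$. Since $W_{\lambda_0}(\psi,\xi)=0$ at $t=0$,
\[
\cG_\sigma(0)=(\sigma-\lambda_0)(\sa+2\sigma\sk).
\]
Normalize so that $\cG_+(0)=1$. Then $\cG_-(0)\le-c$, with $c>0$ independent
of $\eta$. The upper bound for $z_1(t)$ follows from \eqref{Gcoer} and
\eqref{Gup}. The equations
\[
\eta D\psi=kb\phi-\lambda_0\psi-\eta q\psi,\qquad \lambda_0D\phi=-kbA\psi
\]
gain two derivatives at the cost of a fixed power of $1/\eta$. This bounds
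$|z_1(0)|_{H^n}$.

On the given time interval we have
$e^{2(\sigma_+-\sigma_-)t}\le\eta^{-1/16}$. By \eqref{Gineq} and \eqref{Gup},
\[
e^{-2\sigma_-t}\cG_-(t)\le-c+C\eta^{1/16}\log(1/\eta)\le-c/2 .
\]
On the other hand, \eqref{jacobi} for the initial profile and \eqref{Gcoer}
give
\[
\cG_-(t)\ge\alpha(\psi)\ge-\frac{|\psi(t,0)|^2}m-C\eta t\|w\psi\|^2
\ge-\frac{|\psi(t,0)|^2}m-C\eta^{3/16}\log(1/\eta)\,e^{2\sigma_-t}.
\]
As $m\asymp\eta^{1/4}$, we obtain
$|\psi(t,0)|^2\ge c\,\eta^{1/4}e^{2\sigma_-t}\ge c\,\eta^{5/16}e^{2\sigma_+t}$.
\end{proof}

\section{Nonlinear Instability and Reconnection}

The sheet diffuses on the time scale $1/\eta$. We show that perturbations
smaller than any given power of $\eta$ reconnect a fixed power of $\eta$ in a
much shorter time.

\begin{theorem}\label{nonlinear}
There is an absolute constant $\beta>0$ with the following property. Let $b$
satisfy {\rm(P)}, and let $n\ge3$ and $N>0$ be arbitrary. Then there are
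$K,\eta_0>0$ such that for each $\eta\le\eta_0$ the system \eqref{mhd} has a
symmetric solution of period $2\pi/(\kappa_*\eta^{1/4})$ in $x$, defined on
an interval $[0,t_*]$, with
\[
|u(0)|_{H^n}+|B(0)-(b,0)|_{H^n}\le2\eta^N,\qquad
t_*\le K\eta^{-1/2}\log(1/\eta),\qquad \cR(t_*)\ge\eta^\beta .
\]
\end{theorem}

\begin{proof}
We use the bootstrap scheme of Guo and Strauss \cite{GS}. Let
$p=\max(C_3,4)+1$ and $\beta=2p+5$. We may assume $N>\beta$. Put
$K=(N+C_n)/c_*$ and choose $\eps$ as in Proposition \ref{evolution}. Set
\[
\vartheta=\eta^{N+C_n},\qquad E(t)=\vartheta e^{\sigma_+t},
\]
and define $t_*$ by $E(t_*)=\eta^{2p+4}$. Then
$t_*\le K\eta^{-1/2}\log(1/\eta)$.

Let $z$ solve \eqref{pert} with $z(0)=\vartheta z_1(0)$. Consider the largest
subinterval $[0,t')$ of $[0,t_*]$ on which $z$ exists and satisfies
\begin{equation}\label{boot}
|z(t)|_{L_2}\le2\eta^{-1}E(t),\qquad|z(t)|_{H^3}\le\eta .
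\end{equation}
There, \eqref{H3} with $\gamma=c_*$ and Gronwall's inequality give
$|z(t)|_{H^3}\le\eta^{-p}E(t)$. The nonlinear terms in \eqref{pert}, after
the Helmholtz projection, are symmetric, solenoidal, and bounded in $L_2$ by
$C|z|_{H^3}^2$. Duhamel's formula and Proposition \ref{evolution}(i) yield
\begin{equation}\label{duh}
|z(t)-\vartheta z_1(t)|_{L_2}
\le C\eta^{-2p-1}\!\int_0^te^{\sigma_+(t-\tau)}E(\tau)^2d\tau
\le\eta^{-2p-2}E(t)^2\le\eta^2E(t).
\end{equation}
Thus both bounds in \eqref{boot} hold with room to spare. Hence $t'=t_*$,
and \eqref{duh} is valid on $[0,t_*]$.

Finally, consider the linear functional
\[
\varphi(z)=\int_0^\ell h_2(x,0)\sin k_0x\,dx=\pi\psi(0),
\]
where $\psi\cos k_0x$ is the corresponding Fourier component of the flux
function of $h$. Since $|\psi(0)|^2\le\|\psi\|_D^2/k_0\le C|z|_{L_2}^2$, it is
bounded on $L_2$, uniformly in $\eta$. By Proposition \ref{evolution}(ii) and
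\eqref{duh},
\[
\cR(t_*)\ge|\varphi(z(t_*))|\ge(\pi\eta^{1/4}-C\eta^2)E(t_*)\ge\eta^\beta .
\qedhere
\]
\end{proof}

\noindent{\bf Remarks}\\
(i)\, If $(u,B)$ solves \eqref{mhd} with resistivity $\eta$, then
$(u,B)(t/a,x/a,y/a)$ is a solution with resistivity $\bar\eta=a\eta$. For a
sheet of the Sweet--Parker thickness $a=\bar\eta^{1/2}$, Theorem
\ref{nonlinear} gives instability at a wavelength of order $\bar\eta^{3/8}$
in a time $O(\bar\eta^{1/4}\log(1/\bar\eta))$. These are the exponents
predicted in \cite{LSC}, here for a sheet without outflow. In particular, the
diffusive layer that smooths the field $({\rm sign}\,y,0)$ is unstable with
respect to perturbations in any Sobolev space, on a time scale that vanishes
with the resistivity. For $a=\bar\eta^{1/3}$ the largest growth rate in
Theorem \ref{linear} tends to $c_*$, as predicted in \cite{PV}.

\medskip\noindent
(ii)\, The exponent $\beta$ has not been optimized. Theorem \ref{nonlinear}
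concerns the exponential phase only and says nothing about the slower growth
of the islands that is expected to follow \cite{Rut}.

\medskip\noindent
(iii)\, Theorem \ref{linear}(iii) excludes growth faster than the diffusion
of the sheet; it does not assert decay. We have not treated viscous fluids,
nor asymmetric sheets with $b''(0)\ne0$, for which $q$ is singular.

\end{document}
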